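\documentclass[12pt, reqno, a4paper]{amsart}

\usepackage{amssymb}
\usepackage[bookmarks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{example}{Example}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Regev's conjecture for representations]{Regev's conjecture for
representations of Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Lie algebra, polynomial identity, codimension, cocharacter, hook,
Regev's conjecture}
\subjclass[2020]{Primary 17B01; Secondary 16R10, 17B10, 20C30.}

\begin{abstract}
Let $\rho$ be a representation of a Lie algebra in characteristic $0$ whose
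cocharacter lies in a hook, e.g.\ a representation of any dimension of a finite
dimensional Lie algebra. We prove that the codimensions of $\rho$ either vanish
eventually or are asymptotic to $Cn^t\alpha^n$, where $2t$ is an integer and
$\alpha$ is algebraic. Regev's conjecture follows for finite dimensional
representations, for finite dimensional Lie algebras, and for all associative
PI-algebras, with or without a unit.
\end{abstract}

\maketitle

\section{Introduction}

Two conjectures from the 1980s concern the codimensions $c_n(A)$ of a
non-nilpotent associative PI-algebra $A$ in characteristic $0$. According to
S.A.~Amitsur, $d=\lim\sqrt[n]{c_n(A)}$ exists and is an integer. According to
A.~Regev, $c_n(A)\sim Cn^td^n$ with $C>0$ and $t\in\frac12\mathbb Z$. The first
conjecture was proved by A.~Giambruno and M.V.~Zaicev~\cite[Theorem~6.5.2]{ZaiGia}.
The second was proved for algebras with a unit by A.~Berele and
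A.~Regev~\cite{BR08, Berele}. Without a unit, $c_n(A)$ is known to lie between two
positive multiples of $n^td^n$~\cite{GZ14}; see~\cite{AJK} for the value of $t$
and~\cite{CIV} for a recent account.

For Lie algebras, the analog of Amitsur's conjecture holds in finite
dimension~\cite{ZaiLie} and for some almost nilpotent algebras~\cite{RZ}, but
fails in general~\cite{ZM}. For a representation $\rho$ on a finite dimensional
space, A.S.~Gordienko~\cite{Gor} proved that either $c_n(\rho)$ vanishes
eventually or
$$C_1n^{r_1}d(\rho)^n\leqslant c_n(\rho)\leqslant C_2n^{r_2}d(\rho)^n$$
for an explicit integer $d(\rho)$ and some $C_1,C_2>0$, $r_1,r_2\in\mathbb R$. We
replace these bounds with an asymptotic equality and remove the assumption of
finite dimension.

Let $F$ be a field of characteristic $0$ and $F\langle X\rangle$ the free
associative algebra with $1$ on $X=\{x_1,x_2,\ldots\}$. For a representation
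$\rho\colon L\to\mathfrak{gl}(V)$, the ideal $\Id(\rho)$ consists of the
polynomials that vanish on $\rho(L)$. Let $P_n$ be the space of multilinear
polynomials in $x_1,\ldots,x_n$, and write
$$P_n/(P_n\cap\Id(\rho))\cong\bigoplus_{\lambda\vdash n}m_\lambda[\lambda],$$
where $[\lambda]$ is the irreducible $S_n$-module with Young diagram $\lambda$.
The dimension of this module is the \emph{codimension} $c_n(\rho)$. Put
$H(k,l)=\{\lambda\mid\lambda_{k+1}\leqslant l\}$. The cocharacter of $\rho$
\emph{lies in a hook} if one set $H(k,l)$ contains all $\lambda$ with
$m_\lambda\ne0$.

\begin{theorem}\label{TheoremMain}
Let $\rho$ be a representation of a Lie algebra over a field of characteristic
$0$ whose cocharacter lies in a hook. Then either $c_n(\rho)=0$ for all large
$n$, or there exist $C>0$, $t\in\frac12\mathbb Z$, and a real algebraic number
$\alpha\geqslant1$ such that
$$c_n(\rho)\sim Cn^t\alpha^n\quad\text{as }n\to\infty.$$
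\end{theorem}

\begin{corollary}\label{CorRep}
The conclusion holds if $\dim\rho(L)<\infty$ or if $\rho(L)$ generates an
associative PI-algebra. If $\dim V<\infty$, then $\alpha$ is the integer
$d(\rho)$.
\end{corollary}

\begin{corollary}\label{CorAssoc}
Regev's conjecture holds for every non-nilpotent associative PI-algebra over $F$.
\end{corollary}

\begin{corollary}\label{CorLie}
Let $L$ be a non-nilpotent Lie algebra whose cocharacter lies in a hook, e.g.\ one
that satisfies the Capelli identities of some rank or embeds into an associative
PI-algebra. Then $c_n(L)\sim Cn^t\alpha^n$ with $C,t,\alpha$ as in
Theorem~\ref{TheoremMain}. If $\dim L<\infty$, then $\alpha$ is an integer.
\end{corollary}

Section~\ref{SecEx} shows that neither $t$ nor $\alpha$ has to be an integer, even
if $\dim L<\infty$. Some hypothesis is needed, since $c_n(\rho)=n!$ for the regular
representation of a free Lie algebra. We do not treat exponentially bounded
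codimensions outside a hook, and we give no closed formulas for $C$ and $t$.

Our induction uses a hook version of A.R.~Kemer's index~\cite{Kemer}. The operators
of Section~\ref{SecTop} are related to the trace operators of Yu.P.~Razmyslov and
K.A.~Zubrilin~\cite{Razmyslov, Zubrilin}. Deriving asymptotics along residue
classes from a rational series of multiplicities is the method
of~\cite{BR08, Berele}. The two additional steps are the construction of a finitely
generated module without a representability theorem, and the proof that all residue
classes give the same constant. The second step uses the local structure theorem of
M.~Brion, D.~Luna, and Th.~Vust~\cite{BLV}.

A \emph{weak T-ideal} is an ideal $I$ of $F\langle X\rangle$ stable under
substitutions of Lie polynomials for the variables. The ideal $\Id(\rho)$ is one,
and we prove Theorem~\ref{TheoremMain} for the codimensions $c_n(I)$ of any weak
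T-ideal. Extension of scalars preserves weak T-ideals and the numbers $m_\lambda$,
so we assume that $F$ is algebraically closed.

We work with superspaces. Formulas are written as for even elements, and the signs
prescribed by the sign rule are omitted. For a superspace $\mathbb V$ put
$$\mathcal F(\mathbb V)=\bigoplus_n\bigl(P_n/(P_n\cap I)\bigr)\otimes_{S_n}
\mathbb V^{\otimes n}\cong\bigoplus_\lambda m_\lambda S_\lambda(\mathbb V),$$
where $S_\lambda$ is the Schur functor. This is a quotient of the tensor algebra
$T(\mathbb V)$. For a finite set $Z$ of new even variables, let
$\mathcal F_Z(\mathbb V)$ be the part of $\mathcal F(\mathbb V\oplus FZ)$ that is
multilinear in $Z$. A copy of $S_\lambda$ contributes to it the space
\begin{equation}\label{EqSkew}
(S_\lambda)_Z(\mathbb V)=\bigoplus_{\kappa\subseteq\lambda,\ |\lambda/\kappa|=|Z|}
S_\kappa(\mathbb V)\otimes[\lambda/\kappa]
=\bigoplus_{\nu\subseteq\lambda,\ |\nu|=|Z|}S_{\lambda/\nu}(\mathbb V)\otimes[\nu].
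\end{equation}
Lie elements may be substituted for the variables of $Z$. For a Lie element $w$ and
$r=u_1\cdots u_k$, $u_i\in\mathbb V$, we write
$w\cdot r=[\ldots[w,u_1],\ldots,u_k]$. Let $r^{(z)}$ be the substitution
$z\mapsto z\cdot r$, and put $\partial(r)=\sum_{z\in Z}r^{(z)}$. The operators
$r^{(z)}$ define a left action of $T(\mathbb V)^{\otimes Z}$ on
$\mathcal F_Z(\mathbb V)$. The operators $\partial(r)$ commute with the symmetric
group $S_Z$.

\begin{lemma}\label{LemmaNH}
Let $m=|Z|\geqslant1$. Let $\mathcal D\subseteq T(\mathbb V)^{\otimes Z}$ be the
unital subalgebra generated by all $\partial(r)$, and $T'$ the span of the elements
of degree less than $m2^m$. Then
$T(\mathbb V)^{\otimes Z}=\mathcal DT'=T'\mathcal D$.
\end{lemma}
\begin{proof}
The statement is multilinear, so we may take $\mathbb V$ even. Denote parts of
positive degree by $T^+$ and $\mathcal D^+$. For $r\in T^+$ the elements $r^{(z)}$
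commute. By Newton's formulas their elementary symmetric functions lie in
$\mathcal D^+$, so $(r^m)^{(z)}\in\mathcal D^+T(\mathbb V)^{\otimes Z}$. The span
of all $r^m$, $r\in T^+$, is stable under inner derivations. Hence the right ideal
it generates is two-sided, and it contains $(T^+)^{2^m}$ by the Nagata--Higman
theorem. Therefore every monomial of degree at least $m2^m$ lies in
$\mathcal D^+T(\mathbb V)^{\otimes Z}$. Induction on the degree gives the first
equality, and the second is symmetric.
\end{proof}

Let $E=E_0\oplus E_1$ be a superspace of dimension $(a|b)$, $d=a+b\geqslant1$, and
$G=\GL(E_0)\times\GL(E_1)$. Weights of $G$ are vectors $\gamma\in\mathbb Z^d$, with
the coordinates split into blocks of sizes $a$ and $b$. We write
$|\gamma|=\sum\gamma_i$. Let $V_\gamma$ be the irreducible module of highest weight
$\gamma$, and $U\subset G$ the subgroup of upper unitriangular matrices. All
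$G$-modules are rational and graded by the action of the scalars.

For a $G$-module $Q$ and $N\in\mathbb Z$, let $Q[N]$ be the sum of the submodules
$V_\gamma$ with $\min_i\gamma_i\geqslant N$. Its elements are said to have
\emph{depth at least $N$}. This is the largest submodule all of whose weights have
coordinates $\geqslant N$. Thus an equivariant map $Q\otimes Q'\to Q''$ sends
$Q[N]\otimes Q'[N']$ into $Q''[N+N']$. In particular, substitutions of Lie elements
and multiplications by $T(E)$ do not lower the depth in $\mathcal F_Z(E)$.

\begin{lemma}\label{LemmaFG}
Let $S$ be a finitely generated commutative $G$-algebra and $Q$ a finitely generated
equivariant $S$-module. Then the algebras $S[0]$ and $S^U$ are finitely generated,
and $Q[N]$ and $Q^U$ are finitely generated modules over $S[0]$ and $S^U$
respectively.
\end{lemma}
\begin{proof}
Sending $q$ to the function $g\mapsto gq$ identifies $Q[0]$ with
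$(Q\otimes F[\End E_0\times\End E_1])^G$. Similarly,
$Q^U\cong(Q\otimes F[G/U])^G$, and $F[G/U]$ is finitely generated. Now apply
Hilbert's finiteness theorem. For $Q[N]$, first twist $Q$ by a power of the
determinant.
\end{proof}

Let $\Pi(N)=\Pi_{a,b}(N)$ be the union of the diagrams $(N^a)$ and $(b^N)$. For a
diagram $\lambda$, let $\bar\lambda$ be its part lying in the first $a$ rows or the
first $b$ columns, and let $\mu(\lambda)$ be the remaining diagram. If
$\lambda\supseteq(b^a)$, put
$$\gamma(\lambda)=(\lambda_1-b,\ldots,\lambda_a-b;\ \lambda'_1-a,\ldots,\lambda'_b-a).$$
We use the following facts from~\cite{BR87}. The $\mathfrak{gl}(E)$-module
$S_\kappa(E)$ is irreducible if $\kappa\in H(a,b)$ and zero otherwise. As a
$G$-module it is a sum of modules $S_\sigma(E_0)\otimes S_{\tau'}(E_1)$ with
$\sigma,\tau\subseteq\kappa$. If $(b^a)\subseteq\kappa\in H(a,b)$, then
\begin{equation}\label{EqFactor}
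S_\kappa(E)\cong K_0\otimes V_{\gamma(\kappa)},
\end{equation}
where $K_0$ has the character
$\prod_{i\leqslant a,\,j\leqslant b}(\zeta_i+\zeta_{a+j})$. Hence, for
$\kappa\in H(a,b)$ and $N\geqslant d$,
\begin{equation}\label{EqDepth}
S_\kappa(E)[N]\ne0\ \Longrightarrow\ \kappa\supseteq\Pi(N)\ \Longrightarrow\
S_\kappa(E)=S_\kappa(E)[N-d].
\end{equation}

\section{Growth of equivariant modules}\label{SecGrowth}

Let $\Omega=\{p\in\mathbb R_{\geqslant0}^d\mid|p|=1\}$, let $\Omega^\circ$ consist
of its points with positive coordinates, and put $\eta(p)=-\sum p_i\log p_i$. Let
$\delta=(a-1,\ldots,0;b-1,\ldots,0)$ and $\Delta(x)=\prod(x_i-x_j)$, the product
being over pairs $i<j$ in the same block. For a dominant $\gamma\in\mathbb Z_+^d$
with $|\gamma|=n$, the multiplicity of $V_\gamma$ in $E^{\otimes n}$ is
\begin{equation}\label{Eqg}
g(\gamma)=\frac{n!\,\Delta(\gamma+\delta)}{\prod_i(\gamma_i+\delta_i)!}
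\leqslant\frac{n!}{\prod_i\gamma_i!}\leqslant e^{n\eta(\gamma/n)}.
\end{equation}
When $\alpha$ is given, we call a sequence \emph{negligible} if it is
$O(\alpha_1^n)$ for some $\alpha_1<\alpha$.

Let $W$ be a finite dimensional $G$-module concentrated in degree $1$. Put
$S=\Sym(W)$ and $R=S[0]$.

\begin{theorem}\label{TheoremGrowth}
Let $Q=Q[0]$ be a finitely generated equivariant $R$-module with $Q[N]\ne0$ for all
$N$. Then there exist $N'$, $t\in\frac12\mathbb Z$, and an algebraic
$\alpha\geqslant1$ with the following properties. For every small $\varepsilon>0$
and every positive continuous function $\psi$ on $\Omega^\circ$,
$$\sum_{|\gamma|=n,\ \min\gamma\geqslant\varepsilon n}
[Q:V_\gamma]\,g(\gamma)\,\psi(\gamma/n)\sim C_\psi n^t\alpha^n,\qquad C_\psi>0,$$
and the sum of $[Q:V_\gamma]\,g(\gamma)$ over $|\gamma|=n$,
$N'\leqslant\min\gamma<\varepsilon n$, is negligible.
\end{theorem}

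For $p\in\Omega^\circ$ put $\alpha_p=e^{\eta(p)}$ and
$\ell_p(\gamma)=-\sum\gamma_i\log(\alpha_pp_i)$. Note that $\ell_p(p)=0$.

\begin{lemma}\label{LemmaLaplace}
Let $\gamma^{(0)},\omega^{(1)},\ldots,\omega^{(r)}\in\mathbb Z_+^d$ be dominant,
$\omega^{(i)}\ne0$, and put $\omega(k)=\sum k_i\omega^{(i)}$. Suppose that
$p\in\Omega^\circ$ lies in the cone spanned by the $\omega^{(i)}$ and that
$\ell_p(\omega^{(i)})\leqslant0$ for all $i$. Then
$$\sum_{k\in\mathbb Z_+^r,\ |\gamma^{(0)}+\omega(k)|=n}g(\gamma^{(0)}+\omega(k))
=(C(n)+o(1))\,n^t\alpha_p^n,$$
where $t\in\frac12\mathbb Z$ and $C$ is a nonzero nonnegative periodic function.
\end{lemma}
\begin{proof}
Write $\ell=\ell_p$, $\gamma=\gamma^{(0)}+\omega(k)$, and
$u=(\gamma-np)/\sqrt n$. By~\eqref{Eqg},
$$g(\gamma)=\alpha_p^n\,e^{\ell(\gamma)}\,\Delta(\gamma+\delta)\,\pi_n(\gamma),
\qquad\pi_n(\gamma)=n!\prod_i\frac{p_i^{\gamma_i}}{(\gamma_i+\delta_i)!}.$$
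By Stirling's formula, $n^{|\delta|+(d-1)/2}\pi_n(\gamma)$ is $O(e^{-\|u\|})$ for
all $\gamma$. For bounded $u$ it is uniformly asymptotic to a positive constant
times $\exp(-\sum u_i^2/2p_i)$.

Let $J=\{i\mid\ell(\omega^{(i)})=0\}$, and split $k=(k',k'')$ with
$k'\in\mathbb Z_+^J$. Since $\ell(p)=0$, the polytope
$\mathcal P=\{x\in\mathbb R_{\geqslant0}^J\mid\omega(x)=p\}$ is nonempty. Choose
$x^*$ in its relative interior and put $J_0=\{i\in J\mid x^*_i=0\}$. Decompose
$$\{x\in\mathbb R^J\mid|\omega(x)|=0\}=\mathcal E_1\oplus\mathcal E_2,\qquad
\mathcal E_1=\{x\mid\omega(x)=0,\ x_i=0\text{ for }i\in J_0\}.$$
Then $\mathcal P-x^*$ has nonempty interior in $\mathcal E_1$. Let
$\mathcal C=\{v\in\mathcal E_2\mid v_i\geqslant0\text{ for }i\in J_0\}$. This cone
contains a vector $v^*$ with $v_i^*>0$ for all $i\in J_0$: take the
$\mathcal E_2$-component of $x-x^*$, where $x$ is positive and $|\omega(x)|=1$. If
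$v\in\mathcal C$ and $\omega(v)=0$, then $x^*+\epsilon v\in\mathcal P$ for small
$\epsilon>0$, so $v\in\mathcal E_1$ and $v=0$. Hence
$\|\omega(v)\|\geqslant c\|v\|$ on $\mathcal C$ for some $c>0$.

Fix $k''$, and put $\gamma''=\gamma^{(0)}+\omega(k'')$ and $n'=n-|\gamma''|$. The
equation $|\omega(k')|=n'$ has integer solutions exactly when $n'$ is divisible by
$q=\gcd_{i\in J}|\omega^{(i)}|$. Write them as
$$k'=n'x^*+nv_1+\sqrt n\,v_2,\qquad v_i\in\mathcal E_i.$$
The points $(v_1,v_2)$ form a translate of a lattice. Its mesh tends to $0$, and its
covolume is proportional to $n^{-\dim\mathcal E_1-\frac12\dim\mathcal E_2}$. The
condition $k'\geqslant0$ implies that $v_2\in\mathcal C$ and that $v_1$ is uniformly
bounded. In the limit it becomes $(v_1,v_2)\in(\mathcal P-x^*)\times\mathcal C$.
Also $u=\omega(v_2)+O((1+\|k''\|)/\sqrt n)$.

A factor $\gamma_i-\gamma_j+\delta_i-\delta_j$ of $\Delta(\gamma+\delta)$ has the
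form $A(k')+B(k'')$, where $A$ is linear with nonnegative coefficients and
$B\geqslant1$ is affine. There are three cases.
\begin{enumerate}
\item If $p_i>p_j$, the factor is $O(n)$, and it is asymptotic to $n(p_i-p_j)$ for
bounded $v_2$.
\item If $p_i=p_j$ and $A\ne0$, it equals $\sqrt n\,A(v_2)+B(k'')$. Here
$A(v^*)>0$, because $A(x^*)=0$ forces $A$ to be supported on $J_0$.
\item If $A=0$, it equals $B(k'')$.
\end{enumerate}
Let $e_1$ and $e_2$ be the numbers of factors of the first two types. Divide
$g(\gamma)$ by $\alpha_p^nn^{e_1+e_2/2-|\delta|-(d-1)/2}$. For fixed $k''$ the
quotient converges, locally uniformly in $v_2$, to a continuous function that is
nonnegative on $\mathcal C$ and positive near $v^*$. The factor
$e^{\ell(\gamma)}=e^{\ell(\gamma'')}$ decays exponentially in $k''$. So for large
$n$ the quotient is $O(e^{-c'(\|k''\|+\|v_2\|)})$ with $c'>0$, uniformly in all
variables.

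Thus the sum over $k'$ is a Riemann sum for a convergent positive integral, and
dominated convergence applies to the sum over $k''$. We obtain the claim with
$$t=\dim\mathcal E_1+\tfrac12\dim\mathcal E_2+e_1+\tfrac12e_2-|\delta|-\tfrac12(d-1)$$
and $C(n)=\sum C_{k''}$, where $C_{k''}>0$ and the sum is over those $k''$ for which
$q$ divides $n-|\gamma''|$.
\end{proof}

The next lemma will remove the periodicity.

\begin{lemma}\label{LemmaFace}
Let $\bar R$ be the quotient of $R$ by a $G$-stable prime ideal, and $\Lambda$ the
semigroup of weights of $\bar R^U$. Suppose that $p\in\Omega^\circ$ lies in the cone
spanned by $\Lambda$ and that $\ell_p\leqslant0$ on $\Lambda$. Then $\Lambda$
contains two weights on which $\ell_p$ vanishes and whose degrees differ by $1$.
\end{lemma}
\begin{proof}
Choose finitely many weight vectors generating $\bar R^U$. Let $h\ne0$ be the product
of those on whose weights $\ell_p$ vanishes, and let $\omega$ be its weight. The point
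$p$ is a nonnegative combination of these weights, and they are dominant. Hence all
coordinates of $\omega$ are positive, and an equality $\omega_i=\omega_j$ within a
block implies $p_i=p_j$. Let $G_\omega\ltimes U_\omega$ be the Levi decomposition of
the stabilizer of the line $Fh$. We have shown that $\ell_p$ vanishes on the roots of
$G_\omega$. So it is constant on the weights of each irreducible $G_\omega$-module.

Lift $h$ to a highest weight vector $\tilde h\in R$. Since $\tilde h\in S[1]$, we
have $\tilde h^jW\subseteq R$ for large $j$. Therefore the localizations
$S_{\tilde h}$ and $R_{\tilde h}$ coincide, and they map onto $\bar R_h$.

The local structure theorem~\cite{BLV} states that the action of $U_\omega$ identifies
the open set $\{\tilde h\ne0\}\subset W^*$ with $U_\omega\times X'$, for a closed
$G_\omega$-stable subvariety $X'$. Restriction to $X'$ therefore gives a
$G_\omega$-equivariant retraction of algebras
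$\sigma\colon S_{\tilde h}\to(S_{\tilde h})^{U_\omega}$. As
$\tilde h=\sigma(\tilde h)$, the element $h$ is a polynomial in the image $W'$ of
$\sigma(W)$ in $(\bar R_h)^{U_\omega}$.

The $G_\omega$-module $W'$ has degree $1$. A highest weight vector of any of its
irreducible summands is fixed by $U$, so it equals $h'/h^j$ for a weight vector
$h'\in\bar R^U$. Thus $\ell_p\leqslant0$ on all weights of $W'$. Since $h$ is a
nonconstant polynomial in $W'$ and $\ell_p(\omega)=0$, the form $\ell_p$ vanishes on
some summand. The weights of the corresponding $h^j$ and $h'$ are as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremGrowth}]
The associated primes of $Q$ are $G$-stable because $G$ is connected. If
$\mathfrak p$ is a maximal one, the elements killed by $\mathfrak p$ form a nonzero
torsion-free $R/\mathfrak p$-module. So $Q$ has a finite equivariant filtration whose
factors are torsion-free over domains $\bar R=R/\mathfrak p$. Consider one factor
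$Q'$. Let $\omega^{(1)},\ldots,\omega^{(r)}$ be the weights of a set of generators of
$\bar R^U$, and $\Gamma$ the cone they span. By Lemma~\ref{LemmaFG}, the weights of
$Q'^U$ lie at bounded distance from $\Gamma$, and the dimensions of the graded
components of $Q'^U$ grow polynomially.

If $\Gamma\cap\Omega^\circ=\varnothing$, one coordinate vanishes on all of $\Gamma$,
and $Q'[N']=0$ for large $N'$. By hypothesis, not all factors are of this kind.

Suppose $\Gamma\cap\Omega^\circ\ne\varnothing$. The function $\eta$ is strictly
concave, and its derivative at a boundary point of $\Omega$ in the direction of
$\Omega^\circ$ is $+\infty$. Hence it has a unique maximum point $p$ on
$\Gamma\cap\Omega$, and $p\in\Omega^\circ$. The first order condition at $p$ says that
$\ell_p\leqslant0$ on $\Gamma$. Put $\alpha=\alpha_p$ and
$b_n=\sum_{|\gamma|=n}[Q':V_\gamma]g(\gamma)$. By~\eqref{Eqg}, the terms with
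$\gamma/n$ outside any fixed neighborhood of $p$ have a negligible sum.

Passing to an initial module with respect to a monomial order, we write the
$\mathbb Z^d$-graded Hilbert series of $Q'^U$ as a finite sum of series
$$\zeta^{\gamma^{(0)}}\prod_{i\in J}(1-\zeta^{\omega^{(i)}})^{-1},\qquad
J\subseteq\{1,\ldots,r\}$$
(a Stanley decomposition). Since $Q'^U$ contains a shifted copy of $\bar R^U$, the
cones of these summands cover $\Gamma$. The summands whose cones miss $p$ contribute
negligibly to $b_n$, and Lemma~\ref{LemmaLaplace} applies to the others. Therefore
$b_n=(C(n)+o(1))n^t\alpha^n$ with $t\in\frac12\mathbb Z$ and $C$ periodic,
nonnegative, and nonzero.

Let $\omega$ be a weight of $\bar R^U$ with $\ell_p(\omega)=0$. As $Q'$ is
torsion-free, $[Q':V_{\gamma+\omega}]\geqslant[Q':V_\gamma]$. As $\omega$ is dominant,
$\Delta(\gamma+\omega+\delta)\geqslant\Delta(\gamma+\delta)$. So, when $n\to\infty$
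and $\gamma/n\to p$,
$$\liminf\frac{g(\gamma+\omega)}{g(\gamma)}\geqslant\prod_ip_i^{-\omega_i}
=\alpha^{|\omega|}.$$
Hence $C(n+|\omega|)\geqslant C(n)$ for all $n$, and periodicity forces equality. By
Lemma~\ref{LemmaFace}, $C$ is a positive constant. Inserting the weight $\psi$
multiplies it by $\psi(p)$.

It remains to see that $\alpha$ is algebraic. Let
$J=\{i\mid\ell_p(\omega^{(i)})=0\}$. The point $z=\alpha p$ satisfies
$$z\in\mathbb R_{>0}^d,\qquad z\in\langle\omega^{(i)}\mid i\in J\rangle_{\mathbb R},
\qquad z^{\omega^{(i)}}=1\quad(i\in J).$$
If $z'$ is another solution, then $\sum(z_i-z_i')(\log z_i-\log z_i')=0$, so $z'=z$. A
one-point semialgebraic set defined over $\mathbb Q$ has algebraic coordinates, and
$\alpha=|z|$.

Summing over the factors $Q'$, with $\varepsilon$ smaller than all coordinates of the
points $p$, proves the theorem.
\end{proof}

\section{The top layer}\label{SecTop}

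Fix a weak T-ideal $I$ for which $\Sigma=\{\lambda\mid m_\lambda\ne0\}$ is infinite and
lies in a hook. Consider the pairs $(a,b)$ such that every $\Pi_{a,b}(N)$ is contained
in a diagram from $\Sigma$. Choose one with $d=a+b$ maximal; then $d\geqslant1$. By
maximality, $\lambda_{a+1}$ and $\lambda'_{b+1}$ are bounded on the diagrams
$\lambda\in\Sigma$ containing $\Pi(N)$, once $N$ is large. Hence there exist
$s\geqslant0$ and $N_0\geqslant d$ such that
$$\max\{|\mu(\lambda)|\mid\lambda\in\Sigma,\ \lambda\supseteq\Pi(N)\}=s
\quad\text{for all }N\geqslant N_0.$$
Let $\Sigma(N)$ be the set of diagrams at which this maximum is attained.

Take $E$ of dimension $(a|b)$, with a homogeneous basis $e_1,\ldots,e_d$ and the dual
basis $\xi_1,\ldots,\xi_d$. Write $\mathcal F_Z=\mathcal F_Z(E)$. To \emph{restrict} a
variable means to substitute an element of $E$ for it. Let
$M_Z\subseteq\mathcal F_Z$ consist of the elements killed by every restriction of a
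single variable. Put $Y=\{y_1,\ldots,y_s\}$ and $M=M_Y$. The aim of this section is the
following theorem.

\begin{theorem}\label{TheoremModule}
There exist a number $N$, a $G$-module $W$ as in Section~\ref{SecGrowth}, and a
$G$-module $M'$ with $M[N]\subseteq M'\subseteq M$, such that $M'$ is $G$-isomorphic to
a finitely generated equivariant $\Sym(W)[0]$-module.
\end{theorem}

\begin{lemma}\label{LemmaVanish}
\begin{enumerate}
\item A copy of $S_\lambda$ contributes $S_{\bar\lambda}(E)\otimes[\mu(\lambda)]$ to
$M_Z$ if $|Z|=|\mu(\lambda)|$, and nothing otherwise.
\item A nonzero $h\in(S_\lambda)_Z(E)$ has a nonzero restriction that leaves exactly
$|\mu(\lambda)|$ variables.
\item A nonzero $h\in\mathcal F_Z[N_0]$ has a nonzero restriction that leaves at most
$s$ variables. In particular, an element of $\mathcal F_Z[N_0]$ is zero if each of some
$s+1$ variables kills it when restricted.
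\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{EqSkew}, $(S_\lambda)_Z(E)$ is zero for $|Z|<|\mu(\lambda)|$. For
$|Z|=|\mu(\lambda)|$ it equals $S_{\bar\lambda}(E)\otimes[\mu(\lambda)]$, and it is
killed by restrictions. Let $|Z|>|\mu(\lambda)|$. The irreducible
$\mathfrak{gl}(E\oplus FZ)$-module $S_\lambda(E\oplus FZ)$ is graded by the degree in
$Z$, and its component of degree $|\mu(\lambda)|$ is nonzero. An element of $M_Z$ is
killed by $\Hom(FZ,E)$. By the Poincar\'e--Birkhoff--Witt theorem it generates a
submodule lying in degrees $\geqslant|Z|$, so it is zero. This proves (1).

For (2) and (3), restrict as many variables of $h$ as possible without getting zero.
The result lies in some $M_J$. Apply (1), and in case (3) also~\eqref{EqDepth} and the
definition of $s$.
\end{proof}

We can now multiply elements of $M$ by linear forms in new variables. Put
$N_1=N_0+d+s+3$.

\begin{lemma}\label{LemmaInterp}
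Let $m\leqslant2$, $N\geqslant N_1-1$, $f\in M[N]$, and $\chi_1,\ldots,\chi_m\in E^*$.
There is a unique element of $\mathcal F_{Y\cup\{v_1,\ldots,v_m\}}[N_0]$ that is killed
by restricting any $y_j$ and becomes $\chi_1(u_1)\cdots\chi_m(u_m)f$ under each
substitution $v_i\mapsto u_i\in E$. It depends multilinearly and $G$-equivariantly on
$f$ and the $\chi_i$, and it has depth at least $N-m$.
\end{lemma}
\begin{proof}
Uniqueness follows from Lemma~\ref{LemmaVanish}(3). For existence, it suffices
by~\eqref{EqDepth} to consider one copy of $S_\lambda$, $\lambda\in\Sigma(N)$. Put
$Z=Y\cup\{v_1,\ldots,v_m\}$. By Lemma~\ref{LemmaVanish}(2), the restriction map
\begin{equation}\label{EqRes}
(S_\lambda)_Z(E)\longrightarrow\bigoplus_{J\subseteq Z,\ |J|=s}
(S_\lambda)_J(E)\otimes(E^*)^{\otimes(Z\setminus J)}
\end{equation}
is injective. The diagrams $\kappa$ that contribute to~\eqref{EqSkew} are obtained by
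removing $m$ boxes from $\bar\lambda$. These boxes share no row or column with
$\mu(\lambda)$, since $N\geqslant d+s+2$. Hence
$$\dim[\lambda/\kappa]=\binom{s+m}s\dim[\mu(\lambda)]\dim[\bar\lambda/\kappa].$$
By~\eqref{EqFactor} and Pieri's rule,
$\sum_\kappa\dim[\bar\lambda/\kappa]\dim S_\kappa(E)=d^m\dim S_{\bar\lambda}(E)$. So
the two sides of~\eqref{EqRes} have the same dimension, and the map is a
$G$-isomorphism.

Take the preimage of $f\otimes\chi_1\otimes\dots\otimes\chi_m$, placed in the summand
$J=Y$. It has depth at least $N-m$. Restricting any $y_j$ kills it, again by
Lemma~\ref{LemmaVanish}(2).
\end{proof}

We denote this element by $f(y_1,\ldots,y_s)\chi_1(v_1)\cdots\chi_m(v_m)$, and the
result of substituting Lie elements in it by
$$f(w_1,\ldots,w_s)\chi_1(w'_1)\cdots\chi_m(w'_m).$$
Thus the factors are attached to $f$ \emph{before} the substitution is made. By
uniqueness, their order is irrelevant, and a factor $\chi(u)$ with $u\in E$ may be
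replaced by the number $\chi(u)$. We abbreviate
$$w^\perp=w-\sum_l\xi_l(w)e_l.$$
An expression containing $w^\perp$ is to be expanded by linearity, with $\xi_l(w)$ as
an additional factor. An expression in which a variable $v$ enters as $v^\perp$ is
killed by restricting $v$.

For $f\in M[N_1]$, $\chi\in E^*$, $r\in T(E)$, and a Lie element $w\in T(E)$, define
\begin{gather*}
\langle\chi,w\rangle f=f(y_1,\ldots,y_s)\chi(w),\qquad\theta_0(r)f=rf,\\
\theta_j(r)f=f(y_1,\ldots,y_j^\perp\cdot r,\ldots,y_s)\quad(1\leqslant j\leqslant s).
\end{gather*}
These elements lie in $M$. By equivariance, $\langle\chi,w\rangle$ lowers the depth by
at most $1$, and $\theta_j(r)$ does not lower it.

\begin{lemma}\label{LemmaRel}
On $M[N_1]$ the operators $\langle\chi,w\rangle$ commute with each other and with all
$\theta_j(r)$, and $\theta_i(r)$ commutes with $\theta_j(r')$ for $i\ne j$. Moreover,
\begin{gather*}
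\theta_j(r)\theta_j(r')=\theta_j(rr'),\qquad
\theta_j(w)=\sum_l\langle\xi_l,w\rangle\theta_j(e_l),\\
\langle\chi,[w,u]\rangle=\sum_l\langle\chi,[e_l,u]\rangle\langle\xi_l,w\rangle
\qquad(u\in E).
\end{gather*}
\end{lemma}
\begin{proof}
Let $\Phi$ be one of the operators. Appending a factor $\chi(v)$ to the expression that
defines $\Phi f$ gives an element with the two properties that characterize
$(\Phi f)\chi(v)$. So a product of two operators is computed by substituting into this
expression and appending factors. This gives the commutation statements.

By Lemma~\ref{LemmaVanish}(3), applied to the variables $y_1,\ldots,y_s,v$,
\begin{equation}\label{EqThree}
f(y_1,\ldots,y_s)\chi(v^\perp\cdot r)=0,\qquad
f(\ldots,[y_j^\perp,v^\perp],\ldots)=0,\qquad v^\perp f=0.
\end{equation}
For $j\geqslant1$,
$$\theta_j(r)\theta_j(r')f=f(\ldots,y_j^\perp\cdot rr',\ldots)
-\sum_lf(\ldots,e_l\cdot r',\ldots)\xi_l(y_j^\perp\cdot r).$$
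Each term of the last sum is a substitution instance of the first identity
in~\eqref{EqThree}, so it vanishes. For $j=0$ multiplicativity is obvious. The formula
for $\theta_j(w)$ follows from the second and third identities with $v=w$. The last
formula follows from the first identity with $v=w$ and $r=u$.
\end{proof}

Let $\widetilde W=(E^*\otimes\Lambda^2E)\oplus E^{\oplus(s+1)}$, with elements denoted
by $c(\chi,u,u')$ and $\theta_0(u),\ldots,\theta_s(u)$. It has degree $1$, and
$\widetilde W=\widetilde W[-1]$. Let $\mathcal A$ be the graded $G$-superalgebra
generated by $\widetilde W$ with the following relations: the elements $c(\chi,u,u')$
are central, $\theta_i(u)$ and $\theta_j(u')$ commute for $i\ne j$, and
$$[\theta_j(u),\theta_j(u')]=\sum_lc(\xi_l,u,u')\theta_j(e_l).$$
Let $c(\chi,u,u')$ act as $\langle\chi,[u,u']\rangle$. By Lemma~\ref{LemmaRel}, the
elements of $\mathcal A$ of degree $n$ then act on $M[N_1+n]$, compatibly with products.
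This action is only partial, because the generators may lower the depth.

Filter $\mathcal A$ by the degree in the $\theta_j$. The algebra $\gr\mathcal A$ is
supercommutative and generated by $\widetilde W$. So it is a finite module over
$\Sym(W)$, where $W$ is the even part of $\widetilde W$. By Lemma~\ref{LemmaFG}, each
$\gr(\mathcal A[-D])$ is a finite module over $\Sym(W)[0]$. In particular,
$\mathcal A[-D]$ is a finitely generated left $\mathcal A[0]$-module.

\begin{lemma}\label{LemmaExtend}
For some $N_2\geqslant N_1$, the action of $\widetilde W$ extends to compatible
equivariant maps
$$\mathcal A[-D]\otimes M[N]\to M[N-D]\qquad(D\geqslant0,\ N-D\geqslant N_2),$$
such that $x(x'f)=(xx')f$ for $x\in\mathcal A[-D]$, $x'\in\mathcal A[-D']$, and
$f\in M[N_2+D+D']$.
\end{lemma}
\begin{proof}
Let $\tau$ be a central variable of weight $(1,\ldots,1)$, and put
$$\mathcal R=\bigoplus_{D\geqslant0}\mathcal A[-D]\tau^D=(\mathcal A\otimes F[\tau])[0].$$
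By Lemma~\ref{LemmaFG}, $\gr\mathcal R$ is a finitely generated supercommutative
algebra. Hence $\gr\mathcal R$, and therefore $\mathcal R$, is finitely presented as an
associative algebra. Choose a finite presentation that is homogeneous both in the degree
of $\mathcal A$ and in $\tau$, and whose generators span a $G$-module containing $\tau$
and $\widetilde W\tau$. Let $n_0$ bound the $\mathcal A$-degrees of the generators and
relations, and put $N_2=N_1+n_0$.

Consider the external direct sum $\bigoplus_{N\geqslant N_2}M[N]$. Let a generator
$x\tau^D$ map the $N$th summand to the $(N-D)$th by $f\mapsto xf$, and to zero if
$N-D<N_2$. Take a defining relation of degree $D$ in $\tau$. If $N-D<N_2$, all its
monomials kill the $N$th summand. Otherwise no truncation occurs, and the relation holds
on that summand by the choice of $n_0$. So $\mathcal R$ acts on the direct sum. The
central element $\tau$ acts by the inclusions $M[N]\subseteq M[N-1]$, so the resulting
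product $xf$ does not depend on $N$ and $D$.
\end{proof}

Thus $M[N_2]$ is an $\mathcal A[0]$-module. By Lemma~\ref{LemmaRel} and induction on
$\deg r$, the operators $\theta_j(r)$ and $\langle\chi,u\cdot r\rangle$, $u\in E$, act
on $M[N_2+2]$ as elements of $\mathcal A$. These elements depend multilinearly and
equivariantly on $\chi,u,r$, so they lie in $\mathcal A[0]$ and $\mathcal A[-1]$
respectively.

Let $N\geqslant N_2+2d+1$ and $m=|\Pi(N)|$. Put $Z_0=\{z_1,\ldots,z_m\}$ and
$Z=Y\sqcup Z_0$. Let
$$\mathcal B(\mathbb V)\subseteq\mathcal F_Z(\mathbb V)$$
be the sum of the $S_Z$-isotypic components of the types $\nu$ with $\bar\nu=\Pi(N)$.
It is stable under the operators $\partial(r)$ and under multiplication by
$T(\mathbb V)$.

A subdiagram of such a $\nu$ that belongs to $H(a,b)$ is contained in $\Pi(N)$. On the
other hand, only diagrams from $H(a,b)$ occur in the tensor powers of $E$. This has
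three consequences.
\begin{enumerate}
\item[(B1)] If $Z'\subseteq Z$ and $|Z'|>m$, then every $S_{Z'}$-equivariant linear map
$\mathcal B(E)\to\Hom(E^{\otimes Z'},Q)$, where $S_{Z'}$ acts trivially on $Q$, is zero.
In particular, restricting $m+1$ variables kills $\mathcal B(E)$.
\item[(B2)] Restriction of $Z_0$ defines a map
$\beta\colon\mathcal B(E)\to\Hom(K,M[N-d])$, where $K\subseteq E^{\otimes m}$ is the
isotypic component of type $\Pi(N)$. We extend $\beta(\varphi)$ by zero to the other
components.
\item[(B3)] Restricting $m-1$ variables gives elements of depth at least $N-d-1$.
\end{enumerate}
The bounds on the depth come from~\eqref{EqDepth}.

\begin{lemma}\label{LemmaBeta}
For $\varphi\in\mathcal B(E)$, $r\in T(E)$, and $u_1,\ldots,u_m\in E$,
\begin{multline*}
\beta(\partial(r)\varphi)(u_1,\ldots,u_m)
=\sum_{j=1}^s\theta_j(r)\,\beta(\varphi)(u_1,\ldots,u_m)\\
+\sum_{i=1}^m\sum_l\langle\xi_l,u_i\cdot r\rangle\,
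\beta(\varphi)(u_1,\ldots,u_{i-1},e_l,u_{i+1},\ldots,u_m).
\end{multline*}
\end{lemma}
\begin{proof}
Put $f=\beta(\varphi)(u_1,\ldots,u_m)$. Let $\varphi_i$ be obtained from $\varphi$ by
substituting $z_k\mapsto u_k$ for all $k\ne i$. Let $f_{il}\in M$ be obtained from
$\varphi_i$ by $z_i\mapsto e_l$. Let $f_{ijl}\in M$ be obtained from $\varphi_i$ by
$y_j\mapsto e_l$, followed by renaming $z_i$ as $y_j$. Then
\begin{equation}\label{EqExpand}
\varphi_i=\sum_lf_{il}(y_1,\ldots,y_s)\xi_l(z_i)
+\sum_{j,l}f_{ijl}(y_1,\ldots,y_{j-1},z_i,y_{j+1},\ldots,y_s)\xi_l(y_j).
\end{equation}
Indeed, the two sides agree after restricting any one of $y_1,\ldots,y_s,z_i$, so (B3)
and Lemma~\ref{LemmaVanish}(3) apply.

The left side of the required formula equals
$$\sum_jf(\ldots,y_j\cdot r,\ldots)+\sum_i\varphi_i|_{z_i\mapsto u_i\cdot r}.$$
Here
$f(\ldots,y_j\cdot r,\ldots)=\theta_j(r)f+\sum_lf(\ldots,e_l\cdot r,\ldots)\xi_l(y_j)$.
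Using~\eqref{EqExpand}, we find that the two sides of the formula differ by
$$\sum_{j,l}\Bigl(f(\ldots,e_l\cdot r,\ldots)\xi_l(y_j)
+\sum_if_{ijl}(\ldots,u_i\cdot r,\ldots)\xi_l(y_j)\Bigr),$$
where the displayed argument is the $j$th. For fixed $j$ and $l$, the term in
parentheses is the image under a linear map of the tensor
\begin{equation}\label{EqTensor}
f\otimes e_l+\sum_if_{ijl}\otimes u_i\in M[N-d]\otimes E.
\end{equation}

Put $Z'=Z_0\cup\{y_j\}$. Given elements $u_z\in E$, $z\in Z'$, let $f_z\in M$ be obtained
from $\varphi$ by substituting $u_{z'}$ for all $z'\in Z'\setminus\{z\}$ and renaming $z$
as $y_j$. The rule $(u_z)\mapsto\sum_{z\in Z'}f_z\otimes u_z$ defines a map
$E^{\otimes Z'}\to M\otimes E$ that depends $S_{Z'}$-equivariantly on $\varphi$. It is
zero by (B1), and~\eqref{EqTensor} is one of its values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremModule}]
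Regard $\beta(\varphi)$ as an element of $M\otimes K^*$. By Lemma~\ref{LemmaBeta},
$$\beta(\partial(r)\varphi)=\Theta(r)\beta(\varphi),\qquad
\beta(r\varphi)=\theta_0(r)\beta(\varphi)$$
for a $G$-equivariant linear map $\Theta\colon T(E)\to\mathcal A\otimes\End(K^*)$, whose
matrix entries lie in $\mathcal A[-1]$. By equivariance, each product
$\theta_0(r_0)\Theta(r_1)\cdots\Theta(r_k)$ lies in $(\mathcal A\otimes\End(K^*))[0]$.
By~\eqref{EqFactor}, the weights of $K$ have coordinates between $N-d$ and $N$. Hence the
entries of all these products lie in $\mathcal A[-d]$. Since $N\geqslant N_2+2d+1$,
Lemma~\ref{LemmaExtend} and induction on $k$ give
$$\beta\bigl(r_0\,\partial(r_1)\cdots\partial(r_k)\varphi\bigr)
=\bigl(\theta_0(r_0)\Theta(r_1)\cdots\Theta(r_k)\bigr)\beta(\varphi).$$

Moving letters from $E$ to the left, we see that $\mathcal F_Z$ is spanned by the elements
$r_0\prod_{z\in Z}(z\cdot r_z)$, with the factors in any order. Apply Lemma~\ref{LemmaNH}
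and project onto $\mathcal B(E)$. It follows that $\mathcal B(E)$ is spanned by the
elements $r_0\,\partial(r_1)\cdots\partial(r_k)\varphi$ with $\varphi$ of bounded degree.
So all values of all maps $\beta(\varphi)$ lie in
$$M'=\mathcal A[-d]\,M''$$
for a finite dimensional $G$-submodule $M''\subseteq M[N-d]$. The space $M'$ is a finitely
generated $\mathcal A[0]$-module.

We claim that $M[N]\subseteq M'$. Take a copy of $S_\lambda$ with $\lambda\in\Sigma(N)$,
and let $\nu\subseteq\lambda$ be the diagram with $\bar\nu=\Pi(N)$ and
$\mu(\nu)=\mu(\lambda)$. This copy contributes $S_{\lambda/\nu}(E)\otimes[\nu]$ to
$\mathcal B(E)$, which is nonzero because $\lambda/\nu=\bar\lambda/\Pi(N)$. By
Lemma~\ref{LemmaVanish}(2) and stability under $S_Z$, the map $\beta$ is nonzero on this
contribution. Its values span a submodule, for $\mathfrak{gl}(E)$ and $S_Y$, of the
irreducible module $S_{\bar\lambda}(E)\otimes[\mu(\lambda)]$. So they span all of it, and
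the claim follows from~\eqref{EqDepth}.

Finally, filter $M'$ by applying the filtration of $\mathcal A[0]$ to a finite dimensional
$G$-stable generating subspace. Then $\gr M'$ is $G$-isomorphic to $M'$. It is finitely
generated over $\gr\mathcal A[0]$, and hence over $\Sym(W)[0]$.
\end{proof}

\section{Asymptotics of codimensions}

We keep the notation of Section~\ref{SecTop}. Since every $\Sigma(N)$ is nonempty,
Theorem~\ref{TheoremGrowth} applies to $M'$. Let $N'$, $t$, $\alpha$ be the numbers it
provides. Increase $N$ so that $M[N-d]\subseteq M'[N']$, and define $\mathcal B$ with this
new $N$. Put
$$T_n=\sum_{\lambda\in\Sigma(N),\ \lambda\vdash n}m_\lambda\dim[\lambda].$$

\begin{lemma}\label{LemmaHook}
Fix $\varepsilon>0$. Let $\lambda\vdash n$, $\mu=\mu(\lambda)$, $\gamma=\gamma(\lambda)$,
and $p=\gamma/|\gamma|$, where $|\mu|\leqslant s$ and $\min\gamma\geqslant\varepsilon n$.
Then, uniformly as $n\to\infty$,
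\begin{gather}
\dim[\lambda]\sim\frac{n^{|\mu|}}{|\mu|!}\dim[\mu]\,g(\gamma)
\prod_{i\leqslant a,\,j\leqslant b}(p_i+p_{a+j})^{-1},\label{EqHook}\\
\sum_{\gamma'}[K_0\otimes V_\gamma:V_{\gamma'}]\,g(\gamma')\sim g(\gamma)
\prod_{i\leqslant a,\,j\leqslant b}(p_i^{-1}+p_{a+j}^{-1}).\label{EqKlimyk}
\end{gather}
Moreover, $g(\gamma')=O(g(\gamma))$ for dominant $\gamma'$ at bounded distance from
$\gamma$.
\end{lemma}
\begin{proof}
The boxes of the rectangle $(b^a)$ have hook lengths $\gamma_i+\gamma_{a+j}+O(1)$. The other
boxes of $\lambda$ have the same hook lengths as in the diagrams
$(\gamma_1,\ldots,\gamma_a)$, $(\gamma_{a+1},\ldots,\gamma_d)'$, and $\mu$, with boundedly
many exceptions. The exceptional hooks have length at least $\varepsilon n-s$ and change by
at most $s$. So the hook formula gives~\eqref{EqHook}.

Put $x=\gamma+\delta$. By Weyl's character formula, the left side of~\eqref{EqKlimyk} is
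$\sum_wg(\gamma+w)$, where $w$ runs over the weights of $K_0$ with multiplicities and $g$ is
extended to nondominant weights by the quotient in~\eqref{Eqg}. This equals
$$\frac{(|\gamma|+ab)!}{\prod_i(x_i+d)!}\sum_w\Delta(x+w)\prod_i\frac{(x_i+d)!}{(x_i+w_i)!}.$$
The last sum is a polynomial in $x$ that is skew-symmetric in each block, so it is divisible
by $\Delta(x)$. The quotient has the leading form $\sum_w\prod_ix_i^{d-w_i}$. Dividing by
$g(\gamma)$ gives~\eqref{EqKlimyk}.

The last statement follows from~\eqref{Eqg}, since every factor of $\Delta(\gamma+\delta)$ is
at least $1$.
\end{proof}

\begin{lemma}\label{LemmaTop}
We have $T_n\sim Cn^{t+s}\alpha^n$ with $C>0$. For small $\varepsilon>0$, the terms of $T_n$
with $\min\gamma(\lambda)<\varepsilon n$ have a negligible sum.
\end{lemma}
\begin{proof}
By Lemma~\ref{LemmaVanish}(1) and~\eqref{EqFactor}, the diagrams from $\Sigma(N)$ contribute
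to $M$ the $G$-module
$$\bigoplus_{\lambda\in\Sigma(N)}m_\lambda\dim[\mu(\lambda)]\;K_0\otimes V_{\gamma(\lambda)}.$$
By~\eqref{EqDepth}, it lies between $M[N]$ and $M[N-d]\subseteq M'[N']$. So it has the same
multiplicities as $M'$ at all weights with $\min\gamma\geqslant N$.

Let $\lambda\vdash n$. The constituents $V_{\gamma'}$ of $K_0\otimes V_{\gamma(\lambda)}$ have
degree $n-s$, and $\gamma'$ is at bounded distance from $\gamma(\lambda)$. The comparison of
hooks above and~\eqref{Eqg} show that $\dim[\lambda]\leqslant n^{O(1)}g(\gamma')$, with no
assumption on $\min\gamma(\lambda)$. So the second statement follows from
Theorem~\ref{TheoremGrowth}, applied with $2\varepsilon$.

For the remaining $\lambda$, Lemma~\ref{LemmaHook} gives
$$\dim[\lambda]\sim\frac{n^s}{s!}\dim[\mu(\lambda)]
\sum_{\gamma'}[K_0\otimes V_{\gamma(\lambda)}:V_{\gamma'}]\,g(\gamma')\,
\psi\Bigl(\frac{\gamma'}{n-s}\Bigr),$$
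where $\psi(p)=\prod_{i,j}p_ip_{a+j}(p_i+p_{a+j})^{-2}$. Multiply by $m_\lambda$, sum over
$\lambda$, and apply Theorem~\ref{TheoremGrowth} in degree $n-s$. The terms near the cutoff
$\min\gamma=\varepsilon n$ are negligible.
\end{proof}

\begin{lemma}\label{LemmaIdeal}
There is a weak T-ideal $I'\supseteq I$ such that no diagram from $\Sigma(N)$ occurs in the
cocharacter of $I'$ and $c_n(I)-c_n(I')\sim T_n$.
\end{lemma}
\begin{proof}
Let $\mathbb V=FX$. Let $\mathcal K\subseteq\mathcal F(\mathbb V)$ be spanned by the results of
substituting Lie elements of $T(\mathbb V)$ for all variables of $Z$ in elements of
$\mathcal B(\mathbb V)$. Its preimage $I'$ in $F\langle X\rangle$ is a weak T-ideal.
By~\eqref{EqSkew} and the definition of $s$, a copy of $S_\lambda$ in $\mathcal F$ contributes
to $\mathcal B(\mathbb V)$ exactly when $\lambda\in\Sigma(N)$. Renaming the variables of $Z$ as
unused elements of $X$, we see that $\mathcal K$ contains all these copies. It remains to show
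that the other constituents of $\mathcal K$ contribute $o(T_n)$ to the codimension.

Every Lie element is a sum of elements $u\cdot r$ with $u\in\mathbb V$. Hence $\mathcal K$ is
obtained from $T(\mathbb V)^{\otimes Z}\mathcal B(\mathbb V)$ by substituting elements of
$\mathbb V$ for $Z$. By Lemma~\ref{LemmaNH},
$T(\mathbb V)^{\otimes Z}\mathcal B(\mathbb V)=T'\mathcal B(\mathbb V)$. So $\mathcal K$ is a
quotient of the tensor product of $\mathcal B(\mathbb V)$ with a finite sum of tensor powers of
$\mathbb V$. By Pieri's rule, the multiplicity of a diagram $\kappa$ in $\mathcal K$ is
therefore $O(\sum m_\lambda)$, the sum being over the $\lambda\in\Sigma(N)$ that differ from
$\kappa$ in a bounded number of boxes. Each $\lambda$ is paired in this way with boundedly many
$\kappa$.

Let $\kappa\vdash n$, $\kappa\in\Sigma\setminus\Sigma(N)$. We always have
$\dim[\kappa]\leqslant n^{O(1)}\dim[\lambda]$. By Lemma~\ref{LemmaTop}, the pairs with
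$\min\gamma(\lambda)<\varepsilon|\lambda|$ contribute negligibly. For the other pairs,
$\kappa\supseteq\Pi(N)$ when $n$ is large, so $|\mu(\kappa)|<s$. Then
$\dim[\kappa]=O(\dim[\lambda]/n)$ by Lemma~\ref{LemmaHook}. As $|\lambda|=n+O(1)$,
Lemma~\ref{LemmaTop} shows that these pairs contribute $O(T_n/n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremMain}]
Start with $I=\Id(\rho)$ and $\Sigma\subseteq H(k,l)$. If $\Sigma$ is finite, the codimensions
vanish eventually. Otherwise Lemmas~\ref{LemmaTop} and~\ref{LemmaIdeal} give $I'\supseteq I$ such
that $c_n(I)-c_n(I')$ has asymptotics of the required form. Take $\lambda\in\Sigma(N)$ and the
diagram $\nu\subseteq\lambda$ with $\bar\nu=\Pi(N)$, $\mu(\nu)=\mu(\lambda)$. Every diagram from
$\Sigma$ that contains $\nu$ lies in $\Sigma(N)$. So no diagram in the cocharacter of $I'$
contains $\nu$.

Repeat the construction with $I'$. If the process never stopped, it would produce diagrams
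$\nu^{(1)},\nu^{(2)},\ldots\in H(k,l)$ with $\nu^{(i)}\not\subseteq\nu^{(j)}$ for $i<j$. This
contradicts Dickson's lemma, applied to the vectors
$(\nu_1,\ldots,\nu_k,\nu'_1,\ldots,\nu'_l)$. Hence, for large $n$, $c_n(\rho)$ is a finite sum of
sequences asymptotic to $C_in^{t_i}\alpha_i^n$ with $C_i>0$. The terms with the largest
$\alpha_i$, and among them those with the largest $t_i$, give the result.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{CorRep}--\ref{CorLie}]
If $\dim\rho(L)=k$, every polynomial alternating in $k+1$ variables is an identity, so the
cocharacter lies in $H(k,0)$. The cocharacter of an associative PI-algebra $A$ lies in a hook by
the theorem of Amitsur and Regev~\cite{AR}. If $A$ is generated by $\rho(L)$, then
$\Id(A)\subseteq\Id(\rho)$, so the cocharacter of $\rho$ lies in the same hook. For
$\dim V<\infty$, the bounds of~\cite{Gor} give $\alpha=d(\rho)$.

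For Corollary~\ref{CorAssoc}, let $A$, regarded as a Lie algebra, act on $A\oplus F1$ by left
multiplication. This representation has the same multilinear identities as $A$. The number
$\alpha$ is an integer by~\cite[Theorem~6.5.2]{ZaiGia}.

For Corollary~\ref{CorLie}, the map $f\mapsto f(\ad x_1,\ldots,\ad x_n)x_{n+1}$ is an
$S_n$-isomorphism of $P_n$ onto the multilinear Lie polynomials of degree $n+1$. It matches the
identities of the adjoint representation with those of $L$. So $c_{n+1}(L)=c_n(\ad)$, and by the
branching rule the cocharacter of $\ad$ lies in a hook. The Capelli identities confine the
cocharacter of $L$ to some $H(k,0)$. If $L$ embeds into a PI-algebra $A$, its multiplicities are
bounded by those of $A$. For $\dim L<\infty$, the number $\alpha$ is an integer by~\cite{ZaiLie}.
\end{proof}

\section{Examples}\label{SecEx}

\begin{example}
For the natural representation of $\mathfrak{sl}_2(F)$, every diagram with at most three rows
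occurs once and no other diagram occurs~\cite{Procesi}. By~\cite{Regev}, $c_n(\rho)$ is the $n$th
Motzkin number, and
$$c_n(\rho)\sim\frac{3\sqrt3}{2\sqrt\pi}\,n^{-3/2}\,3^n.$$
So $t$ need not be an integer.
\end{example}

The next example adapts the construction of M.V.~Zaicev and S.P.~Mishchenko~\cite{ZM} to
representations.

\begin{example}
Let $L=\langle h,b_1,b_2,b_3\rangle_F$, where $[h,b_i]=ib_i$ and $[b_i,b_j]=0$. Let $\rho$ be the
regular representation of $L$ on its universal enveloping algebra $U(L)$. Then $3<\alpha<4$.
\end{example}
\begin{proof}
Here $\Sigma\subseteq H(4,0)$. We have $\lambda\in\Sigma$ exactly when some polynomial
$f(x_1,\ldots,x_4)\notin\Id(\rho)$ of multidegree $\lambda$ is invariant under all substitutions
$x_j\mapsto x_j+cx_i$, $i<j$. Since $U(L)$ is a domain, $\Sigma$ is closed under addition.

The standard polynomial of degree $3$ takes the value $-b_1b_2$ at $(h,b_1,b_2)$, so
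$(1,1,1,0)\in\Sigma$. The alternation of
$$[y,x_1]\,[y,[y,x_2]]\,[y,[y,[y,x_3]]]\,x_4$$
in $x_1,\ldots,x_4$ takes the value $12\,b_1b_2b_3h$ at $y=h$,
$(x_1,\ldots,x_4)=(b_1,b_2,b_3,h)$. So some $\lambda\in\Sigma$ has $\lambda_4>0$. Hence there is
$\kappa\in\Sigma$ with $\kappa_4>0$ and $\kappa/|\kappa|$ so close to
$(\frac13,\frac13,\frac13,0)$, along a segment, that $\eta(\kappa/|\kappa|)>\log3$. The diagrams
$k\kappa$, $k\to\infty$, show that $\alpha>3$.

Now let $f$ correspond to $\lambda\in\Sigma$, and put $B=\langle b_1,b_2,b_3\rangle_F$. By Zariski
density, $f$ has a nonzero value with $x_1\notin B$. By invariance we may take
$x_2,x_3,x_4\in B$. So $f$ has a nonzero image in
$$U\bigl(Fx_1\ltimes(F[D]\otimes F^3)\bigr)\cong\Sym(F[D]\otimes F^3)\otimes F[x_1],$$
where $D=\ad x_1$ and $F^3=\langle x_2,x_3,x_4\rangle_F$. This image is a highest weight vector of
$\GL_3$ of weight $\sigma=(\lambda_2,\lambda_3,\lambda_4)$. By the Cauchy formula it lies in
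$S_\sigma(F[D])\otimes F[x_1]$, where the degree in $D$ is at least $\lambda_3+2\lambda_4$.
Therefore $\lambda_1\geqslant\lambda_3+2\lambda_4$.

The multiplicities $m_\lambda$ are polynomially bounded, because $P_n/(P_n\cap\Id(\rho))$ embeds
into $\Hom(L^{\otimes n},U_{\leqslant n}(L))$. By~\eqref{Eqg}, $\log\alpha$ is at most the maximum
of $\eta$ on $\{p\in\Omega\mid p_1\geqslant p_3+2p_4\}$. This set does not contain
$(\frac14,\frac14,\frac14,\frac14)$, so $\alpha<4$.
\end{proof}

\end{document}
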